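\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\P{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\R{\mathbb{R}}
\def\CC{\mathbb{C}}

\title{\textsf{Sharp Pointwise Estimates for Marginals of Convex Bodies}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We obtain the sharp form of the pointwise central limit theorem of Eldan and Klartag. Project an isotropic, log-concave probability measure on $\R^n$ onto a typical subspace of dimension $\ell\le c\sqrt n$. We show that the resulting density equals the standard gaussian density up to a relative error of $C(\ell^2+|x|^4)/n$, simultaneously for all $|x|\le cn^{1/4}$. The dimension, the radius and the error are optimal up to universal constants. We also find the optimal trade-off between the error and the measure of the set of exceptional subspaces.
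\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\R^n$ with a log-concave density $f$, for instance a uniform point in a convex body. Assume that $X$ is isotropic, that is, $\EE X=0$ and $Cov(X)=Id$. For a subspace $E$ of dimension $\ell$, let $f_E$ be the density of the orthogonal projection $Proj_E(X)$, and let $\gamma(x)=(2\pi)^{-\ell/2}e^{-|x|^2/2}$. Random subspaces are always drawn from the rotation-invariant probability measure on the Grassmannian $G_{n,\ell}$. Unless stated otherwise, $c,C,c',C'$ etc.\ are positive universal constants, which may differ between occurrences.

\medskip
By Klartag's central limit theorem \cite{K1,K2}, $f_E$ is close to $\gamma$ in $L^1$ for most $E$, as long as $\ell$ is at most a small power of $n$. Eldan and Klartag \cite{EK} made this pointwise. They found $C,c_1,c_2,c_3,c_4>0$ such that for all $n$, all $X$ as above and all $\ell\le n^{c_1}$,
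\begin{equation}\label{ek}
\P\left\{\sup_{x\in E,\ |x|\le n^{c_4}}\left|\frac{f_E(x)}{\gamma(x)}-1\right|\le\frac{C}{n^{c_3}}\right\}\ge 1-C\exp(-n^{c_2}).
\end{equation}
Their argument gives $c_1=c_3=1/100$ and $c_4=1/700$. They point out that these values are not optimal and that $c_4$ cannot exceed $1/4$. The purpose of this paper is to find the correct estimate. Put
$$\Delta(\rho,p)=\frac{\rho^4}{n}+\frac{\rho^3\sqrt p}{n}+\rho^3\left(\frac pn\right)^{3/2}.$$

\begin{thm}\label{main}
Let $X$ be an isotropic random vector in $\R^n$ with a log-concave density, let $1\le\ell\le n$ and let $p\ge1$. With probability at least $1-e^{-p}$, a random $E\in G_{n,\ell}$ satisfies
\begin{equation}\label{maineq}
\left|\frac{f_E(x)}{\gamma(x)}-1\right|\le C\Delta(\rho,p)
\end{equation}
for all $x\in E$ such that $\rho:=\sqrt\ell+|x|\le c\min\{n^{1/4},\sqrt{n/p}\}$.
\end{thm}

In particular, if $\ell\le c\sqrt n$, then with probability at least $1-e^{-5\ell}$,
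\begin{equation}\label{clean}
\left|\frac{f_E(x)}{\gamma(x)}-1\right|\le C\,\frac{\ell^2+|x|^4}{n}\qquad\text{for all }x\in E,\ |x|\le cn^{1/4}.
\end{equation}
The Euclidean ball shows that (\ref{clean}) is best possible, and that the error need not tend to zero once $\ell$ is of order $\sqrt n$ or $|x|$ is of order $n^{1/4}$. The two terms of $\Delta$ that involve $p$ are attained by the product of exponential distributions; see Proposition \ref{sharp}. For the exponents in (\ref{ek}) this gives the following.

\begin{cor}\label{exponents}
Let $c_1,c_2,c_3,c_4>0$ and $a=\max\{c_1/2,c_4\}$. Then (\ref{ek}) holds, for a suitable $C$, provided that
\begin{equation}\label{region}
c_3\le\min\left\{1-4a,\ \ 1-3a-\frac{c_2}{2},\ \ \frac32(1-c_2)-3a\right\}.
\end{equation}
When $c_4\ge c_1/2$, this condition is also necessary. Over all admissible quadruples, the suprema of $c_1,c_2,c_3,c_4$ are $1/2,\ 1,\ 1,\ 1/4$, respectively.
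\end{cor}

The condition $c_4\ge c_1/2$ says that the radius in (\ref{ek}) reaches $\sqrt\ell$, which is where the gaussian mass lies.

\medskip
Log-concavity enters our proof through two facts only. There are $\sigma,L\ge1$ such that
\begin{equation}\label{hyp}
Var\,h(X)\le\sigma^2\,\EE|\nabla h(X)|^2\qquad\text{and}\qquad\sup f\le L^n,
\end{equation}
where $h$ is any locally Lipschitz function with $\EE h(X)^2<\infty$. For isotropic log-concave $X$ one may take $L\le C$, by the solution of the slicing problem by Klartag and Lehec \cite{KL1}. One may also take $\sigma\le C$. This is the Kannan--Lov\'asz--Simonovits (KLS) conjecture, recently proved by Bizeul, Klartag and Lehec \cite[Theorem 1.1]{BKL}, Song and Zhang \cite{SZ}, and Balasubramanian and Kasiviswanathan \cite{BK}. We deduce Theorem \ref{main} from an expansion that assumes only (\ref{hyp}). Set
$$Q_E(x)=\frac16\,\EE\left[(x\cdot X)^3-3(x\cdot X)\,|Proj_E(X)|^2\right].$$

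\begin{thm}\label{edge}
Let $X$ be an isotropic random vector in $\R^n$ whose density $f$ satisfies (\ref{hyp}). Let $\sqrt n\le p\le n$ and $R=\sigma^{-1}\sqrt{n/p}$. With probability at least $1-e^{-2p}$, a random $E\in G_{n,\ell}$ satisfies
$$\left|\frac{f_E(x)}{\gamma(x)}-1-Q_E(x)\right|\le C\,\frac{\rho^4}{R^4}$$
for all $x\in E$ with $\rho=\sqrt\ell+|x|\le cR$. Here $c,C>0$ depend only on $L$.
\end{thm}

If there is any such $x$, the proof shows that $f_E$ has a continuous version, and this is the version we mean.

\medskip
The central limit problem for convex bodies was raised in \cite{ABP,BV}, and relative estimates for one-dimensional marginals were obtained by Sodin \cite{Sod} and Klartag \cite{K2}. The thin-shell bound used in \cite{EK} has since been improved, notably in \cite{GuM}, and the optimal variance bound was proved in \cite{KL2}. The sharp results on marginals that we know of concern $\ell=1$ and additive errors. Klartag and Sodin \cite{KS} found the rate $1/n$ for independent coordinates. Bobkov, Chistyakov and G\"otze \cite{BCG} obtained it up to a logarithm under a Poincar\'e inequality. For log-concave measures, the rate $1/n$ was recently proved by Hu \cite{Hu} in the metric $W_1$, and by Klartag \cite{K4} in the Kolmogorov distance and in the $L^2$-distance between densities. Integrating (\ref{maineq}) against $\gamma$ bounds the total-variation distance by $C\ell^2/n$ in mean square. For $\ell=1$ this contains the Kolmogorov bound of \cite{K4}.

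\medskip
Our method differs from that of \cite{EK}, in which the measure is convolved with a gaussian and then deconvolved. We study the Taylor expansion of $e^{-z\cdot z/2}\,\EE e^{z\cdot X}$, and show that on a typical subspace its term of degree $k$ is at most $(C|z|/R)^k$, for all $k\le cR^2$. Section \ref{sec2} bounds the cumulants of $X$ and evaluates them at a complex gaussian vector, which does not see the traces of a tensor. In Section \ref{sec3} we return to real vectors, by an identity in which all traces are accounted for by the single variable $|X|^2-n$. Section \ref{sec4} passes from Taylor coefficients to densities. The theorems are proved in Section \ref{sec5}, and the examples are in Section \ref{sec6}.

\section{Cumulants are bounded operators}\label{sec2}

In Sections \ref{sec2}--\ref{sec5}, $X$ is isotropic and satisfies (\ref{hyp}). The product $z\cdot w=\sum z_iw_i$ on $\CC^n$ and the pairing $\langle\cdot,\cdot\rangle$ of tensors are bilinear. We write $|\cdot|$ for the Euclidean (Hilbert--Schmidt) norm and $\|\cdot\|_q$ for the $L^q$-norm of a random variable. For a real symmetric $k$-tensor $T$ and $1\le j<k$, let $T^{(j)}$ be $T$ arranged as an $n^j\times n^{k-j}$ matrix.

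The Poincar\'e inequality implies exponential concentration \cite{GM}: for a $1$-Lipschitz function $h$,
\begin{equation}\label{gm}
\|h(X)-\EE h(X)\|_q\le C\sigma q\qquad(q\ge1).
\end{equation}
Hence $\phi(z)=\EE e^{z\cdot X}$ is holomorphic near the origin of $\CC^n$. Define real symmetric tensors $T_k$ and $A_k(x)$ by
$$\log\phi(z)=\frac{z\cdot z}{2}+\sum_{k\ge3}\langle T_k,z^{\otimes k}\rangle,\qquad\frac{e^{z\cdot x}}{\phi(z)}=\sum_{k\ge0}\langle A_k(x),z^{\otimes k}\rangle.$$
Up to factorials, these are the cumulants and the Appell polynomials of $X$. Both are central to the proofs of the KLS conjecture. Part (i) of the next lemma is the easy converse of the Song--Zhang criterion, and for log-concave $X$ a bound of the type (ii) with $j=1$ is in \cite{BKL}.

\begin{lem}\label{cum}
{\rm (i)} $|\EE\,W A_k(X)|\le\sigma^k\|W\|_2$ for every real random variable $W\in L^2$ and every $k\ge0$.

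{\rm (ii)} $\|T_k^{(j)}\|_{op}\le(2\sigma)^k$ for all $k\ge3$ and $1\le j<k$.
\end{lem}

\textbf{Proof:} We have $A_0=1$, and $\EE A_k(X)=0$ for $k\ge1$. Differentiation in $x_i$ multiplies the generating function by $z_i$. Thus, for a real symmetric tensor $S$ with slices $S_i=S(e_i,\cdot)$,
$$\partial_i\langle A_k,S\rangle=\langle A_{k-1},S_i\rangle,\qquad\sum_i|S_i|^2=|S|^2.$$
The Poincar\'e inequality and induction on $k$ give
\begin{equation}\label{appell}
\|\langle A_k(X),S\rangle\|_2\le\sigma^k|S|.
\end{equation}
Since $A_k$ is symmetric, (\ref{appell}) holds for all $S$, and (i) follows by duality.

By (\ref{appell}), the $n^a\times n^b$ matrix $B_{ab}=\EE\,A_a(X)\otimes A_b(X)$ has operator norm at most $\sigma^{a+b}$. Moreover,
$$\log\frac{\phi(z+w)}{\phi(z)\phi(w)}=\log\Big(1+\sum_{a,b\ge1}\langle B_{ab},z^{\otimes a}\otimes w^{\otimes b}\rangle\Big).$$
Compare the terms of degree $j$ in $z$ and $k-j$ in $w$. On the left we get $\binom kj\langle T_k,z^{\otimes j}\otimes w^{\otimes(k-j)}\rangle$. On the right we get a sum over pairs of compositions of $j$ and of $k-j$ into the same number $m$ of positive parts. There are at most $2^k$ such pairs. Each contributes $\pm m^{-1}\langle B,z^{\otimes j}\otimes w^{\otimes(k-j)}\rangle$, where $B$ is a Kronecker product of matrices $B_{ab}$, so that $\|B\|_{op}\le\sigma^k$. Thus $\binom kjT_k^{(j)}$ is the sum of the matrices $\pm B/m$, multiplied on both sides by the orthogonal projections onto symmetric tensors. This proves (ii). \hfill$\square$

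\medskip
Let $Z$ be a standard complex gaussian vector in $\CC^n$, normalized by $\EE|Z|^2=n$. The next lemma is in the spirit of Lata{\l}a's estimates for gaussian chaos \cite{La}. We need explicit dependence on the degree, so we give a direct proof, which begins with a decoupling as in \cite{Kw}.

\begin{lem}\label{chaos}
Let $T$ be a real symmetric $k$-tensor and let $q\ge2$. Then
\begin{equation}\label{ch1}
\|\langle T,Z^{\otimes k}\rangle\|_q\le(kq)^{k/2}|T|.
\end{equation}
If $k\ge3$ and both $T^{(1)}$ and $T^{(2)}$ have operator norm at most one, then
\begin{equation}\label{ch2}
\|\langle T,Z^{\otimes k}\rangle\|_q\le Ck\,(kq)^{(k-2)/2}(\sqrt n+q).
\end{equation}
\end{lem}

\textbf{Proof:} Write $Z=(Z_1+\dots+Z_k)/\sqrt k$, with independent standard complex gaussian vectors $Z_a$. The family $Y_a=Z_a-Z/\sqrt k$ is independent of $Z$, and its law is invariant under multiplication by $e^{i\alpha}$. Every monomial of positive degree in the $Y_a$ therefore has mean zero, and
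$$\langle T,Z^{\otimes k}\rangle=k^{k/2}\,\EE\left[\langle T,Z_1\otimes\dots\otimes Z_k\rangle\,|\,Z\right].$$
For any matrix $M$ we have $\|\,|MZ|\,\|_q\le\sqrt q\,|M|$, by the singular value decomposition and the triangle inequality in $L^{q/2}$. Use Jensen's inequality, and then apply this bound conditionally to $Z_k,Z_{k-1},\dots$ in turn. After $k$ steps we obtain (\ref{ch1}). After $k-2$ steps we obtain
\begin{equation}\label{twoleft}
\|\langle T,Z^{\otimes k}\rangle\|_q\le k^{k/2}q^{(k-2)/2}\,\big\|\,|M(Z_1)Z_2|\,\big\|_q,
\end{equation}
where $M(z)=\sum z_iM_i$ is the $n^{k-2}\times n$ matrix $T(z,\cdot,\cdot)$.

Under the assumptions of (\ref{ch2}), $\|M(z)\|_{op}\le|M(z)|\le|z|$ and $\EE|M(Z)|^2=|T|^2\le n$. By Wick's formula,
$$\EE\,Tr\big(M(Z)^*M(Z)\big)^2=\Big|\sum_iM_i^*M_i\Big|^2+\Big|\sum_iM_iM_i^*\Big|^2=|T^{(1)}T^{(1)*}|^2+|T^{(2)*}T^{(2)}|^2\le2|T|^2.$$
Hence $\EE\|M(Z)\|_{op}\le(2n)^{1/4}$. Gaussian concentration gives $\|\nu(Z)\|_q\le\EE\nu(Z)+C\sqrt q\,\sup_{|z|=1}\nu(z)$ for every seminorm $\nu$. Applying this first in $Z_2$ and then in $Z_1$,
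\begin{align*}
\big\|\,|M(Z_1)Z_2|\,\big\|_q&\le\big\|\,|M(Z_1)|\,\big\|_q+C\sqrt q\,\big\|\,\|M(Z_1)\|_{op}\big\|_q\\
&\le\sqrt n+C\sqrt q+C\sqrt q\,\big((2n)^{1/4}+C\sqrt q\big)\le C'(\sqrt n+q).
\end{align*}
Together with (\ref{twoleft}), this proves (\ref{ch2}). \hfill$\square$

\section{Taylor coefficients on a random subspace}\label{sec3}

Consider the expansion into homogeneous polynomials
$$\Psi(z):=e^{-z\cdot z/2}\phi(z)=\sum_{k\ge0}\Psi_k(z).$$
By isotropy, $\Psi_0=1$, $\Psi_1=\Psi_2=0$ and $\Psi_3(z)=\langle T_3,z^{\otimes3}\rangle=\EE(z\cdot X)^3/6$. We measure a polynomial of degree $k$ in $L^{p/k}$, because H\"older's inequality makes this scale of norms submultiplicative. The sphere $S^{n-1}$ carries its uniform probability measure.

\begin{prop}\label{key}
Let $\sqrt n\le p\le n$ and $\delta=\sigma\sqrt{p/n}$. Then
\begin{equation}\label{key1}
\|\Psi_k\|_{L^{p/k}(S^{n-1})}\le(C\delta)^k\qquad(1\le k\le p/2).
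\end{equation}
Moreover, for every $q\ge2$,
\begin{equation}\label{key2}
\|\Psi_3\|_{L^q(S^{n-1})}\le C\sigma^3\left(\frac{\sqrt q}{n}+\Big(\frac qn\Big)^{3/2}\right).
\end{equation}
\end{prop}

\textbf{Proof:} Let $u,v$ be centered gaussian vectors in $\R^n$ with covariance $Id/n$, such that $u,v,X$ are independent. Then $\zeta=u+iv$ is distributed as $\sqrt{2/n}\,Z$. The length of $u$ is independent of its direction, and $\|\,|u|\,\|_s\ge1$ for $s\ge2$. So it suffices to prove both bounds for the random variables $\Psi_k(u)$.

\medskip
\emph{Step 1: an identity.} Put
$$V=\frac{|X|^2-n}{2n},\qquad D=\frac{1+\zeta\cdot\zeta-|u|^2}{2}=\frac{1-|v|^2}{2}+i\,u\cdot v.$$
We work with formal power series in $t$. All coefficients are polynomials in $u,v,X$, and expectations are taken coefficientwise. Since $\EE_ve^{itv\cdot X}=e^{-t^2|X|^2/(2n)}$, we have
$$e^{tu\cdot X}=e^{t^2/2}\,e^{t^2V}\,\EE_ve^{t\zeta\cdot X}.$$
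Take the expectation in $X$, multiply by $e^{-t^2|u|^2/2}$, and use $\phi(t\zeta)=e^{t^2\zeta\cdot\zeta/2}\Psi(t\zeta)$. This yields
\begin{equation}\label{ident}
\Psi(tu)=\EE_v\left[e^{t^2D}\,\Psi(t\zeta)\,F(t)\right],
\end{equation}
where
$$F(t)=\EE_X\frac{e^{t^2V}e^{t\zeta\cdot X}}{\phi(t\zeta)}=\sum_{j,m\ge0}t^{j+2m}\langle S_{jm},\zeta^{\otimes j}\rangle,\qquad S_{jm}=\frac{\EE\,V^mA_j(X)}{m!}.$$

\emph{Step 2: the last two factors.} Call a series $\sum H_kt^k$ with random coefficients \emph{tame} if $H_0\in\{0,1\}$ and $\|H_k\|_{p/k}\le(C\delta)^k$ for $1\le k\le p/2$, with a universal $C$. H\"older's inequality gives
$$\|H_jH'_{k-j}\|_{p/k}\le\|H_j\|_{p/j}\,\|H'_{k-j}\|_{p/(k-j)}.$$
Thus the product of two tame series is tame. So is the exponential of a tame series without constant term, since $k$ has $2^{k-1}$ compositions.

By Lemma \ref{cum}(ii) and (\ref{ch2}), for $3\le k\le p/2$,
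$$\|\langle T_k,\zeta^{\otimes k}\rangle\|_{p/k}\le(2\sigma)^k(2/n)^{k/2}\cdot Ck\,p^{(k-2)/2}(\sqrt n+p)\le(C'\delta)^k,$$
where we used $\sqrt n\le p$. Hence $\Psi(t\zeta)=\exp\big(\sum_{k\ge3}t^k\langle T_k,\zeta^{\otimes k}\rangle\big)$ is tame.

Next, $0\le n-(\EE|X|)^2\le\sigma^2$, so (\ref{gm}) gives $\|\,|X|-\sqrt n\,\|_q\le C\sigma q$. Consequently
\begin{equation}\label{V}
\|V\|_q\le C\sigma^2\left(\frac{q}{\sqrt n}+\frac{q^2}{n}\right)\qquad(q\ge1).
\end{equation}
For $1\le m\le p$ it follows that
$$\frac{\|V^m\|_2}{m!}\le\left(C\sigma^2\Big(\frac1{\sqrt n}+\frac mn\Big)\right)^m\le(C'\delta)^{2m}.$$
By Lemma \ref{cum}(i), $|S_{jm}|\le\sigma^j(C'\delta)^{2m}$. If $j+2m=k\le p/2$, then (\ref{ch1}) gives
$$\|\langle S_{jm},\zeta^{\otimes j}\rangle\|_{p/k}\le(2p/n)^{j/2}|S_{jm}|\le(C\delta)^k.$$
Thus $F$ is tame, and so is $\sum H_jt^j:=\Psi(t\zeta)F(t)$.

\medskip
\emph{Step 3: the first factor.} This factor is not tame, but we only need to average it in $v$. For fixed $u$, standard gaussian moment bounds give $\|D\|_{L^{2m}(v)}\le Cm(1+|u|)/\sqrt n$. By (\ref{ident}) and the Cauchy--Schwarz inequality,
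$$|\Psi_k(u)|\le\sum_{j+2m=k}\frac{|\EE_vH_jD^m|}{m!}\le\sum_{j+2m=k}\big(\EE_v|H_j|^2\big)^{1/2}\left(\frac{C(1+|u|)}{\sqrt n}\right)^m.$$
Now take the $L^{p/k}$-norm in $u$, using H\"older's inequality with exponents $p/j$ and $p/(2m)$. Since $p/j\ge2$, the first factor contributes at most $\|H_j\|_{p/j}\le(C\delta)^j$. Since $\|1+|u|\|_p\le C$ and $1/\sqrt n\le\delta^2$, the second contributes at most $(C\delta)^{2m}$. This proves (\ref{key1}).

Finally, the coefficient of $t^3$ in (\ref{ident}) is
$$\Psi_3(u)=\EE_v\langle T_3,\zeta^{\otimes3}\rangle+u\cdot\EE[VX].$$
By Lemma \ref{cum}(ii) and (\ref{ch2}), the first term has $L^q$-norm at most $C\sigma^3n^{-3/2}\sqrt q(\sqrt n+q)$. By isotropy and (\ref{V}), $|\EE[VX]|\le\|V\|_2\le C\sigma^2/\sqrt n$, so the second has $L^q$-norm at most $C\sigma^2\sqrt q/n$. This proves (\ref{key2}). \hfill$\square$

\medskip
For a polynomial $P$ and a subspace $E\subseteq\R^n$, write
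$$\|P\|_E=\sup\{|P(z)|\,;\ z\in E+iE,\ |z|\le1\}.$$
To pass from moments to this norm we use the argument of Brudnyi and Ganzburg \cite{BG}. It rests on the Remez inequality: if $P$ is a real polynomial of degree at most $k$ on $[0,1]$ and $A\subseteq[0,1]$ has measure at least $1/2$, then $\sup_{[0,1]}|P|\le8^k\sup_A|P|$.

\begin{lem}\label{restrict}
Let $P$ be a real homogeneous polynomial of degree $k\ge1$ on $\R^n$, and let $p\ge\max\{\ell,k\}$. With probability at least $1-e^{-3p}$, a random $E\in G_{n,\ell}$ satisfies $\|P\|_E\le C^k\|P\|_{L^{p/k}(S^{n-1})}$.
\end{lem}

\textbf{Proof:} Fix $E$, and let $m$ be the maximum of $|P|$ on the unit ball $B_E$ of $E$, attained at $x_0$. By the Remez inequality, $|P|\ge9^{-k}m$ on at least half of each segment joining $x_0$ to the boundary of $B_E$. A subset of $[0,1]$ of measure at least $1/2$ has mass at least $2^{-\ell}$ with respect to $\ell s^{\ell-1}ds$. Polar coordinates about $x_0$ thus show that $|P|\ge9^{-k}m$ on at least a $2^{-\ell}$ fraction of $B_E$. By homogeneity, and since $\ell\le p$, the number $m^{p/k}$ is at most $18^p$ times the average of $|P|^{p/k}$ over the unit sphere of $E$.

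By polarization, the symmetric $k$-linear form of $P$ has norm at most $e^km$ on $E$. Hence $\|P\|_E\le(e\sqrt2)^km$. Averaging over $E$ gives $\EE\|P\|_E^{p/k}\le C^p\|P\|_{L^{p/k}(S^{n-1})}^{p/k}$, and Markov's inequality finishes the proof. \hfill$\square$

\section{Inverting the Fourier transform}\label{sec4}

Write $\hat f(t)=\EE e^{it\cdot X}$. The restriction of $\hat f$ to $E$ is the Fourier transform of $f_E$. We first discard the high frequencies. This is the only place where the bound on $\sup f$ is used.

\begin{lem}\label{high}
There is $c>0$, depending only on $L$, with the following property. If $0<r\le\sqrt n$ and $1\le\ell\le cr^2$, then with probability at least $1-e^{-3n}$ a random $E\in G_{n,\ell}$ satisfies
$$\int_{\{t\in E;\,|t|\ge r\}}|\hat f(t)|\,dt\le e^{-cr^2}.$$
\end{lem}

\textbf{Proof:} Let $q\ge2$ and $q'=q/(q-1)$. Beckner's sharp Hausdorff--Young inequality \cite{Be} states that
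$$\int_{\R^n}|\hat f|^q\le(2\pi)^n\left(\frac{(q')^{q-1}}{q}\right)^{n/2}\Big(\int_{\R^n}f^{q'}\Big)^{q-1}.$$
Here $(q')^{q-1}\le e$ and $(\int f^{q'})^{q-1}\le\sup f\le L^n$. Let $\omega_d$ be the surface area of $S^{d-1}$, so that $\omega_n\ge(2/\sqrt n)^n$. In polar coordinates,
$$\EE\int_E|\hat f(t)|^q|t|^{n-\ell}dt=\frac{\omega_\ell}{\omega_n}\int_{\R^n}|\hat f|^q\le\omega_\ell\left(\pi\sqrt e\,L\sqrt{n/q}\right)^n.$$
Set $b=(\pi^2e^9L^2)^{-1}$ and $q=n/(br^2)\ge2$. The right-hand side becomes $\omega_\ell e^{-4n}r^n$. Hence, with probability at least $1-e^{-3n}$,
$$\int_E|\hat f(t)|^q\,(|t|/r)^{n-\ell}dt\le\omega_\ell r^\ell e^{-n}.$$
Put $s=(n-\ell)/(q-1)$. If $c\le b/4$, then $s\ge br^2/2\ge2\ell$, and so
$$\int_{\{t\in E;\,|t|\ge r\}}(|t|/r)^{-s}dt=\frac{\omega_\ell r^\ell}{s-\ell}\le\omega_\ell r^\ell.$$
By H\"older's inequality, the integral in the statement is at most
$$\omega_\ell r^\ell e^{-n/q}\le(Cr/\sqrt\ell)^\ell e^{-br^2}.$$
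This is at most $e^{-br^2/2}$ when $\ell/r^2$ is small enough in terms of $b$. \hfill$\square$

\medskip
The remaining step is deterministic. It uses only finitely many Taylor coefficients, so we do not need the series for $\Psi$ to converge on a large ball.

\begin{lem}\label{invert}
Let $\kappa>0$, let $K\ge4$ be an even integer and let $r=e^{-2}\sqrt K$. Suppose that $E\in G_{n,\ell}$ satisfies
$$\|\Psi_k\|_E\le(16K)^{-k/2}\quad(1\le k\le K),\qquad\int_{\{t\in E;\,|t|\ge r\}}|\hat f(t)|\,dt\le e^{-\kappa K}.$$
Then $f_E$ is continuous, and for all $x\in E$ with $\rho=\sqrt\ell+|x|\le c\sqrt K$,
$$\left|\frac{f_E(x)}{\gamma(x)}-1-Q_E(x)\right|\le C\,\frac{\rho^4}{K^2}.$$
The constants here and in the proof depend only on $\kappa$.
\end{lem}

\textbf{Proof:} Continuity holds because $\hat f$ is integrable on $E$. We may assume that $\ell\le c^2K$. On $E+iE$ define $P=\sum_{k\le K}\Psi_k$ and $h(z)=e^{z\cdot z/2}P(z)$. Since $y\le e^{y^2/2}$ for $y\ge0$,
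\begin{equation}\label{Pbound}
|P(z)|\le\sum_{k\le K}2^{-k}\left(\frac{|z|}{2\sqrt K}\right)^k\le2e^{|z|^2/8}.
\end{equation}
Thus the entire function $h$ is bounded by $2e^K$ for $|z|\le\sqrt K$. By Cauchy's estimates, its homogeneous parts satisfy $|h_k(z)|\le2e^{K-2k}$ for $|z|\le r$. By construction, $h_k(z)=\EE(z\cdot X)^k/k!$ for $k\le K$. Since $K$ is even, Taylor's formula for $e^{iy}$ shows that for $t\in E$ with $|t|\le r$,
$$|\hat f(t)-h(it)|\le\frac{\EE(t\cdot X)^K}{K!}+\sum_{k\ge K}|h_k(it)|=h_K(t)+\sum_{k\ge K}|h_k(it)|\le6e^{-K}.$$
For $|t|\ge r$, (\ref{Pbound}) gives $|h(it)|\le2e^{-3|t|^2/8}\le2e^{-r^2/4}e^{-|t|^2/8}$. Therefore
\begin{equation}\label{L1}
\int_E|\hat f(t)-h(it)|\,dt\le6e^{-K}\left(\frac{Cr}{\sqrt\ell}\right)^\ell+e^{-\kappa K}+2(8\pi)^{\ell/2}e^{-r^2/4}\le Ce^{-c'K},
\end{equation}
for some $c'>0$ and all sufficiently small $c$.

Let $G$ be a standard gaussian vector in $E$. Shifting the contour from $t$ to $t-ix$ gives
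$$(2\pi)^{-\ell}\int_Ee^{-it\cdot x}h(it)\,dt=\gamma(x)\,\EE P(x+iG).$$
Also $1/\gamma(x)\le e^{\rho^2}\le e^{c'K/2}$ if $c$ is small. So (\ref{L1}) and Fourier inversion yield
\begin{equation}\label{approx}
\left|\frac{f_E(x)}{\gamma(x)}-\EE P(x+iG)\right|\le Ce^{-c'K/2}\le\frac{C'}{K^2}.
\end{equation}
A direct computation shows that $\EE\Psi_3(x+iG)=Q_E(x)$. Since $\|\,|G|\,\|_k\le\sqrt{\ell+k}$, we have
\begin{equation}\label{wick}
|\EE\Psi_k(x+iG)|\le\|\Psi_k\|_E\,(\rho+\sqrt k)^k.
\end{equation}
For $k\le K$ we have $\rho+\sqrt k\le2\sqrt K$. Hence
$$|\EE P(x+iG)-1-Q_E(x)|\le\sum_{k=4}^K2^{4-k}\left(\frac{\rho+\sqrt k}{4\sqrt K}\right)^4\le C\,\frac{\rho^4}{K^2}.$$
As $\rho\ge1$, the lemma follows from this and (\ref{approx}). \hfill$\square$

\section{Proof of the main theorem}\label{sec5}

\textbf{Proof of Theorem \ref{edge}:} We may assume that $1\le\sqrt\ell\le cR$, since otherwise there is no $x$ to consider. Note that $R=1/\delta$ and $R^2\le n/p\le p$. In particular $\ell\le p$. By (\ref{key1}) and Lemma \ref{restrict}, outside an event of probability $(p/2)e^{-3p}$,
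$$\|\Psi_k\|_E\le(C_0/R)^k\qquad(1\le k\le p/2),$$
where $C_0\ge1$ is universal. Let $K$ be the largest even integer not exceeding $R^2/(16C_0^2)$. Then $K\le p/2$, and $K\ge\max\{4,R^2/(32C_0^2)\}$ if $c$ is small. Thus the first hypothesis of Lemma \ref{invert} holds. By Lemma \ref{high} with $r=e^{-2}\sqrt K$, the second holds outside an event of probability $e^{-3n}$, with $\kappa$ depending only on $L$. The two exceptional probabilities add up to at most $e^{-2p}$, and Lemma \ref{invert} gives the result. \hfill$\square$

\medskip
\textbf{Proof of Theorem \ref{main}:} By \cite{KL1} and \cite{BKL}, (\ref{hyp}) holds with $\sigma,L\le C$. We may assume that $p\le n$ and $\ell\le\sqrt n$. Apply Theorem \ref{edge} with $\max\{p,\sqrt n\}$ in place of $p$. With probability at least $1-e^{-2p}$, throughout the stated range of $x$,
\begin{equation}\label{rem}
\left|\frac{f_E(x)}{\gamma(x)}-1-Q_E(x)\right|\le C\left(\frac{\rho^4}{n}+\frac{\rho^4p^2}{n^2}\right).
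\end{equation}
Since $\rho\le\sqrt{n/p}$, the right-hand side is at most $C\Delta(\rho,p)$.

Let $q=p+\ell$. Apply Lemma \ref{restrict} to $\Psi_3$, with $3q$ in place of $p$, and use (\ref{key2}) and (\ref{wick}). With probability at least $1-e^{-9q}$, for all $x\in E$,
$$|Q_E(x)|\le C\rho^3\left(\frac{\sqrt q}{n}+\Big(\frac qn\Big)^{3/2}\right)\le C'\Delta(\rho,p).$$
In the last step we used $(\ell/n)^{3/2}\le\sqrt\ell/n\le\rho/n$. Finally, $e^{-2p}+e^{-9q}\le e^{-p}$. \hfill$\square$

\section{The estimate is sharp}\label{sec6}

We use two isotropic log-concave vectors. The vector $X^{ball}$ is uniform in the ball of radius $\sqrt{n+2}$, and $X^{exp}$ has independent, centered, standard exponential coordinates. Both are familiar test cases for $\ell=1$; see \cite{Sod} and \cite{Hu}.

\begin{prop}\label{sharp}
{\rm (i)} For $X^{ball}$ and every $E\in G_{n,\ell}$, we have $f_E(0)/\gamma(0)\le\exp(-\ell^2/(4n+8))$.

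{\rm (ii)} Let $p\ge5$ and $\sqrt\ell\le r\le c\min\{n^{1/4},\sqrt{n/p}\}$. For at least one of $X^{ball}$ and $X^{exp}$, with probability greater than $e^{-p}$,
$$\sup_{x\in E,\ |x|\le r}\left|\frac{f_E(x)}{\gamma(x)}-1\right|\ge c'\Delta(r,p).$$
For $X^{ball}$, this supremum is at least $c'r^4/n$ for every $E$.
\end{prop}

\textbf{Proof:} Put $N=n+2$. For $X^{ball}$ and $|x|^2<N$,
$$f_E(x)=\frac{\Gamma(N/2)}{(\pi N)^{\ell/2}\,\Gamma((N-\ell)/2)}\left(1-\frac{|x|^2}{N}\right)^{(n-\ell)/2}.$$
Since $(\log\Gamma)'(y)\le\log y$,
$$\log\frac{f_E(0)}{\gamma(0)}\le\int_{(N-\ell)/2}^{N/2}\log\frac{2y}{N}\,dy\le-\frac{\ell^2}{4N},$$
which is (i). In the setting of (ii), regard $w=\log(f_E/\gamma)$ as a function of $s=|x|^2$. Then $w''(s)=-(n-\ell)/(2(N-s)^2)\le-c/n$. Hence $|w|\ge cr^4/n$ at one of the points $0,\ r^2/2,\ r^2$. As $r^4\le n$, the assertion about $X^{ball}$ follows.

For $X^{exp}$ we have $\Psi_3(\theta)=\frac13\sum\theta_i^3$. Let $g$ be a standard gaussian vector in $\R^n$ and let
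$$b=\frac{\sqrt p}{4}\left(e_1+\frac{(1,\dots,1)}{\sqrt n}\right),\qquad\text{so that }|b|^2\le p/4.$$
Write
$$\sum_i(g_i+b_i)^3=\sum_i(b_i^3+3b_ig_i^2)+\sum_i(g_i^3+3b_i^2g_i).$$
The first sum is at least $p^{3/2}/64+\frac34\sqrt{p/n}\,|g|^2$, and the second is odd in $g$. With probability at least $1/4$, the second sum is non-negative and $\sqrt n/2\le|g|\le2\sqrt n$. On this event $|g+b|\le3\sqrt n$, so $g+b$ lies in
$$A=\left\{y\,;\ \Psi_3(y/|y|)\ge\tilde c\,\big(\sqrt p/n+(p/n)^{3/2}\big)\right\}$$
for a universal $\tilde c>0$. By the Cauchy--Schwarz inequality,
$$\P(g\in A)\ge e^{-|b|^2}\,\P(g+b\in A)^2\ge e^{-p/4}/16.$$

Now choose a random $E$ and a uniform unit vector $\theta\in E$. Then $\theta$ is uniform on $S^{n-1}$. With probability at least $e^{-p/4}/16-e^{-2p}>e^{-p}$, both $\theta\in A$ and (\ref{rem}) hold. The function $s\mapsto Q_E(s\theta)$ is the sum of $s^3\Psi_3(\theta)$ and a linear term, so
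$$Q_E(r\theta)-2Q_E(r\theta/2)=\tfrac34r^3\Psi_3(\theta).$$
By (\ref{rem}) with $\rho\le2r$, the supremum in (ii) is therefore at least
$$\frac{\tilde c}{4}\,r^3\left(\frac{\sqrt p}{n}+\Big(\frac pn\Big)^{3/2}\right)-C\left(\frac{r^4}{n}+\frac{r^4p^2}{n^2}\right)\ge\frac{\tilde c}{8}\,\Delta(r,p)-C'\,\frac{r^4}{n}.$$
Here we used $r\sqrt{p/n}\le c$, with $c$ small. If $C'r^4/n\le\tilde c\,\Delta(r,p)/16$, then $X^{exp}$ is the required example. Otherwise $X^{ball}$ is. \hfill$\square$

\medskip
\textbf{Proof of Corollary \ref{exponents}:} Assume (\ref{region}). Since $c_3>0$, we have $a<1/4$ and $a<(1-c_2)/2$. For large $n$, Theorem \ref{main} applies with $p=n^{c_2}$ to all $\rho\le2n^a$, and $\Delta(\rho,p)\le Cn^{-c_3}$. For bounded $n$, (\ref{ek}) is trivial if $C$ is large.

Conversely, assume (\ref{ek}). Proposition \ref{sharp}(i) gives $c_3\le1-2c_1$. Apply Proposition \ref{sharp}(ii) with
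$$\ell=1,\qquad p=\min\{n^{c_2}/2,\ c^2n\},\qquad r=\min\{n^{c_4},\ cn^{1/4},\ c\sqrt{n/p}\}.$$
For large $n$ we have $e^{-p}>C\exp(-n^{c_2})$, and hence $\Delta(r,p)\le C'n^{-c_3}$. In particular, $r/n^{1/4}$ and $r\sqrt{p/n}$ tend to zero. This forces $r=n^{c_4}$ and $p=n^{c_2}/2$ for large $n$, and (\ref{region}) follows with $c_4$ in place of $a$. The remaining assertions are immediate. \hfill$\square$

\medskip
{\bf Remarks.} The proof of Theorem \ref{main} applies to every isotropic $X$ satisfying (\ref{hyp}), with $\rho$ replaced by $\sigma\rho$ and with constants depending on $L$. Thus the earlier bound $\sigma^2\le C\log n$ of Klartag \cite{K3} already gives (\ref{ek}) whenever the inequality (\ref{region}) is strict. The KLS theorem is needed only to remove logarithms.

The term $Q_E(x)$ vanishes when $X$ is symmetric, and it always vanishes at $x=0$. In these two cases, Theorem \ref{edge} gives the bound (\ref{clean}) with probability at least $1-e^{-2\sqrt n}$.

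We leave two questions open. When $c_4<c_1/2$, so that the ball in (\ref{ek}) has negligible mass, we do not determine the best dependence on $c_2$. Also, the threshold $\ell\approx\sqrt n$ is sharp for pointwise estimates, but we make no such claim for the total-variation metric.

\end{document}
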